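\documentclass[12pt,a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\mi}{\mathrm{i}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\title{Complex poles, real saddles,\\ and complete integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
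\noindent
Kovalevskaya discovered her integrable top by asking for solutions which are meromorphic in complex time.
This Painlev\'e property has served as a test for integrability ever since.
Whether it forces first integrals to exist is a classical open question.

\smallskip\noindent
We give a positive answer for real Hamiltonian systems, with any number $n$ of degrees of freedom, which possess a nonresonant real saddle on a compact energy level.
If all solutions are meromorphic, then there exist $n$ independent, globally meromorphic first integrals in involution.
For algebraic systems the integrals are rational, and the generic solution is a linear motion on an abelian variety.
No integral besides the energy is assumed, and nothing is assumed about the order, number, or distribution of the poles.

\smallskip\noindent
The result covers natural mechanical systems on compact configuration spaces whose potential has a nonresonant maximum.
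Examples show that the conclusion on abelian varieties fails without compactness, without nonresonance, or with a center in place of the saddle.
\end{abstract}

\tableofcontents

\section{Introduction}\label{Int}

\subsection{Poles and integrals}
The mathematical pendulum is solved by elliptic functions.
In complex time, its only singularities are poles.
In 1889, Kovalevskaya asked which heavy rigid bodies share this property \cite{Kow}.
She found one new case.
By separate computations, she then found an additional first integral and a solution in theta functions.

The pattern has recurred many times.
Parameters which make the solutions meromorphic turn out to make the system integrable.
Following \cite{ARS}, this experience became the \emph{Painlev\'e test}; see the survey \cite{RGB}, and \cite{CMV} for the H\'enon--Heiles family.
In each instance, however, the integrals have to be found afterwards, by other means.
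The underlying question is the following.

\begin{center}
\emph{Do meromorphic solutions force a Hamiltonian system to be integrable?}
\end{center}

See \cite{Koz} for the history of the relation between single-valued solutions and first integrals, and \cite{Ver} for one explicit statement that a proof is missing.

\subsection{From integrals to poles}
Most rigorous results point the other way.
Ziglin \cite{Zig}, and Morales-Ruiz and Ramis \cite{Mor}, showed how first integrals restrict the monodromy and the Galois group of variational equations.
Yoshida related them to the exponents of Laurent solutions \cite{Yos}.
Adler and van Moerbeke showed that linear flows on abelian varieties must possess full families of Laurent solutions \cite{AvM82}.
They also proved a converse \cite{AvM89}; see the monograph \cite{AvMV}.
That converse starts from a system whose constants of motion are already given.

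\subsection{From poles to integrals}
The closest earlier work which starts from the Painlev\'e property is by Ercolani and Siggia \cite{ES}.
They augment phase space to a symplectic manifold on which the flow exists for all complex times, as Okamoto had done for the Painlev\'e equations \cite{Oka}.
They derive degree bounds for integrals in the case of Hamiltonians which separate on hyperelliptic curves.

In low dimension, the theory of foliations applies.
Guillot and Rebelo classified vector fields with single-valued solutions on complex surfaces \cite{GR}.
Rebelo and Reis showed that meromorphic solutions imply Liouvillian first integrals on invariant surfaces \cite{RR}.
We do not know of a published theorem which derives a complete set of integrals from meromorphy in arbitrary dimension.

\subsection{Imaginary periods}
We will look at the equilibria of the real flow, rather than at the poles.
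An orbit which leaves an equilibrium as a power series in $e^{\mu t}$, with real $\mu$, has imaginary period $2\pi\mi/\mu$.
Ushiki combined such parametrizations with Liouville's theorem to exclude saddle connections of entire planar diffeomorphisms \cite{Ush}.
Fiedler excluded entire connecting orbits of flows, for real nonresonant spectra, by comparing their Fourier coefficients in imaginary time at the two ends \cite{Fie}.
Lemmas \ref{lemedge} and \ref{lemzero} use imaginary periods and a two-sided comparison of this kind, in the presence of poles.

\subsection{Real nonresonant saddles}
Let $X\subseteq\CC^N$ be a closed connected complex submanifold of dimension $2n$, with a holomorphic symplectic form and a holomorphic Hamiltonian $H$.
We assume these data to be real, i.e.\ compatible with complex conjugation.
We speak of the \emph{algebraic case} if $X$ is an affine variety and the form and $H$ are regular algebraic.
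A real polynomial $H$ on $X=\CC^{2n}$ is the simplest example.
We write Hamilton's equations as
\begin{equation}\label{ode}
\dot x=v(x),\qquad vg=\{g,H\},
\end{equation}
and make three assumptions.

\begin{itemize}
\item[(P)] \emph{Painlev\'e property.} The components $x_1(t),\dots,x_N(t)$ of every local solution extend to meromorphic functions of $t\in\CC$.
\item[(S)] \emph{Saddle.} There is a real equilibrium $p_0$ with real eigenvalues $\pm\mu_1^0,\dots,\pm\mu_n^0$, where $\mu_1^0,\dots,\mu_n^0$ are linearly independent over $\mathbb{Q}$.
\item[(C)] \emph{Compactness.} The connected component $M$ of $p_0$ in the real energy level $\{x\in X\cap\RR^N: H(x)=H(p_0)\}$ is compact.
\end{itemize}

\subsection{Meromorphic flows with a saddle are completely integrable}

\begin{thm}\label{thmint}
Assume {\rm(P), (S), (C)}.\\
Then \eqref{ode} possesses $n$ functionally independent, real, meromorphic first integrals $F_1=H,F_2,\dots,F_n$ on all of $X$, with $\{F_k,F_l\}=0$.
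In the algebraic case they can be chosen rational.
\end{thm}

By an \emph{abelian leaf} we mean a Lagrangian submanifold $Y\subset X$ with the following properties.
It is a closed algebraic subvariety of $\CC^N$.
It is isomorphic to the complement of a divisor in an abelian variety $A$ of dimension $n$.
The field $v$ is tangent to $Y$ and extends to a constant vector field on $A$.
The solutions on $Y$ are therefore quotients of theta functions, evaluated along straight lines.

\begin{thm}\label{thmab}
Assume {\rm(P), (S), (C)}.\\
Then every point in an open dense subset of a complex neighborhood of $p_0$ lies on an abelian leaf, along which $F_1,\dots,F_n$ are constant.
In the algebraic case, the same holds for every point in a nonempty Zariski open subset of $X$.
\end{thm}

In the algebraic case, we summarize the two conclusions as \emph{algebraic complete integrability}.
Note that we admit rational integrals here, whereas \cite{AvMV} works with polynomial ones.
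Kovalevskaya's criterion then becomes necessary and sufficient.

\begin{cor}\label{coriff}
In the algebraic case, assume {\rm(S)} and {\rm(C)}.
Then the following are equivalent.
\begin{itemize}
\item[\rm(i)] The solutions are meromorphic on $\CC$ for a nonempty open set of initial values in $X$.
\item[\rm(ii)] All solutions are meromorphic on $\CC$.
\item[\rm(iii)] The system is algebraically completely integrable.
\end{itemize}
\end{cor}

How restrictive are (S) and (C)?
Both concern the real system only, and neither requires solving it.
Suppose $H$ is the sum of a Riemannian kinetic energy and a potential $V$, over a compact real configuration space.
Then (C) is automatic.
At a maximum of $V$, the $(\mu_k^0)^2$ are the eigenvalues of $-\mathrm{Hess}\,V$ with respect to the metric.
Thus (S) only asks that the $\mu_k^0$ be rationally independent.
No Diophantine condition is involved.
The Kovalevskaya top itself, at zero area constant, has $\mu^0=(1,\sqrt2)$.

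Some assumption beyond (P) is unavoidable; see section \ref{Exa}.
We do not settle the existence of integrals for systems whose compact real levels contain no nonresonant saddle.

\subsection{Overview}
Section \ref{Com} completes the flow.
In section \ref{Sep}, the one-dimensional separatrices close up to a finite graph of Riemann spheres.
Section \ref{Act} continues the formal Birkhoff coordinates along this graph and shows that the formal actions match.
The central step is the zero estimate of section \ref{Zer}: a polynomial of degree $d$, with coefficients depending on the actions, is determined by $O(d^n)$ Fourier coefficients.
Section \ref{Fib} constructs compact level sets of the actions, provided these converge.
Section \ref{Pro} proves the main results, including that convergence.
Section \ref{Exa} contains examples.

\section{Complete flows in complex time}\label{Com}

We assume (P), (S), (C) from now on.
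Our first lemma is a version of the augmented phase space of \cite{ES,Oka}, constructed abstractly as in Palais \cite{Pal}.

\begin{lem}\label{lemcomp}
The manifold $X$ is open and dense in a connected Hausdorff complex manifold $\tX$, to which $H$ and the symplectic form extend holomorphically.
The extended form is symplectic, and $v$ generates a holomorphic flow $\Phi^t$ on $\tX$ for all $t\in\CC$.
The coordinates $x_j$ are meromorphic on $\tX$, and $\tX\setminus X$ is the union of their polar sets.
\end{lem}

\begin{proof}
Let $\tX$ be the set of all meromorphic solutions $\gamma$.
Away from its poles, each $\gamma$ stays in $X$ and solves \eqref{ode}, by the identity theorem.
Let $X_t\subset\tX$ consist of the solutions without a pole at time $t$.
Evaluation $\gamma\mapsto\gamma(t)$ is a bijection $X_t\to X$.

For $\gamma\in X_t\cap X_{t'}$, join $t$ to $t'$ by a path which avoids the poles of $\gamma$.
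Holomorphic dependence on initial values along this path shows that the transition map has open domain and is holomorphic.
It preserves $H$ and the symplectic form.
Any two solutions lie in a common $X_t$ with rational $t$.
Hence $\tX$ is a connected, second countable Hausdorff manifold.
Time shift defines the holomorphic flow $\Phi^t$.
We identify $X$ with $X_0$, which is dense because poles are isolated.

Meromorphy of $x_j$ is an instance of Levi's extension theorem.
We recall the argument.
Fix $\gamma_0$ without poles on $|t|=r$, and a small connected neighborhood $U$ of $\gamma_0$.
Let $a_k(\gamma)$, $k\ge1$, be the Laurent coefficient of $t^{-k}$ in $x_j(\Phi^t\gamma)$ on $|t|=r$.
It is holomorphic on $U$.
A polynomial $Q=b_0+\dots+b_mt^m$ clears the poles in $|t|<r$ precisely if
\begin{equation}\label{hankel}
b_0a_k(\gamma)+\dots+b_ma_{k+m}(\gamma)=0\qquad\text{for all }k\ge1.
\end{equation}
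For each $\gamma$ there is an $m$ for which this system has rank at most $m$.
By Baire's theorem and the identity theorem for its minors, one $m$ serves for all $\gamma\in U$.
Cramer's rule provides holomorphic solutions $b_i(\gamma)$, not all identically zero.
Thus $x_j(\Phi^t\gamma)$ is meromorphic in $(t,\gamma)$, for $|t|<r$.
Since $(t,\gamma)\mapsto\Phi^t\gamma$ is a submersion, $x_j$ is meromorphic near $\gamma_0$.
Finally, if all $x_j$ are holomorphic at $\gamma_0$, then $\gamma_0$ has no pole at $t=0$.
\end{proof}

\section{Rational separatrices}\label{Sep}

Let $\Lambda:=\ZZ\mu_1^0+\dots+\ZZ\mu_n^0\subset\RR$.
By (S), this is a free abelian group of rank $n$.
We call an equilibrium $p\in M$ a \emph{vertex} if its eigenvalues are $\pm\mu_1,\dots,\pm\mu_n$ for some basis $\mu_1,\dots,\mu_n$ of $\Lambda$.
Vertices are isolated points of the analytic set $\{v=0\}$, and $M$ is compact.
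Hence there are only finitely many.
Let $\cE\subset\Lambda$ be the finite set of all their eigenvalues.

Fix a vertex $p$, with linearization $L$.
Signs and numbering are at our disposal, so $\mu_1$ may be any of its $2n$ eigenvalues.
In real local coordinates centered at $p$ we solve
\begin{equation}\label{BB}
\mu_1w\,\Gamma'(w)=v(\Gamma(w)),\qquad \Gamma(w)=\Gamma_1w+\Gamma_2w^2+\dots,
\end{equation}
with a real eigenvector $\Gamma_1\neq0$.
For $k\ge2$ the matrices $k\mu_1-L$ are invertible, with inverses of order $1/k$.
Therefore the $\Gamma_k$ are real and unique, and the series converges by the usual majorants.
The identity
\begin{equation}\label{equi}
\Phi^t\Gamma(w)=\Gamma(e^{\mu_1t}w)
\end{equation}
extends $\Gamma$ to an injective holomorphic immersion $\CC\to\tX$.
Since $M$ is compact and invariant in real time, $\Gamma(\RR)\subset M$.

\begin{lem}\label{lemedge}
The separatrix $\Gamma$ extends to a holomorphic immersion $\PP^1\to\tX$.
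Its endpoint $q=\Gamma(\infty)$ is a vertex, possibly $q=p$.
The eigenvalues at $q$ are $\pm\mu_1',\dots,\pm\mu_n'$, where
\begin{equation}\label{muprime}
\mu_1'=-\mu_1,\qquad \mu_k'=\mu_k+m_k\mu_1\quad(k\ge2),
\end{equation}
with integers $m_k$.
\end{lem}

\begin{proof}
Let $\tau:=2\pi\mi/\mu_1$.
By \eqref{equi}, the closed analytic set
\[
P:=\{\gamma\in\tX:\ \Phi^\tau\gamma=\gamma,\ H(\gamma)=H(p)\}
\]
contains $\Gamma(\CC)$.
The $2n-2$ eigenvalues $e^{\pm\tau\mu_k}$, $k\ge2$, of $D\Phi^\tau(p)$ are pairwise distinct and different from $1$.
By the implicit function theorem, the fixed points of $\Phi^\tau$ near $p$ lie on a smooth surface tangent to the eigenplane of $\pm\mu_1$.
The Hessian of $H$ is nondegenerate on that plane.
Hence $P$ has dimension one at $p$.

An irreducible component of $P$ which contains $\Gamma(\CC)$ is therefore a closed curve in $\tX$.
Its normalization $C$ is a connected Riemann surface, and the map $C\to\tX$ is proper.
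The map $\Gamma$ lifts to a holomorphic injection $\CC\to C$.
By uniformization, this lift is either bijective or the standard inclusion $\CC\subset\PP^1$.
In the first case $\Gamma$ would be proper, which contradicts $\Gamma(\RR)\subset M$.
So $\Gamma$ extends to $\PP^1$.
By \eqref{equi}, the point $q=\Gamma(\infty)\in M$ is an equilibrium.

The characteristic polynomial of $D\Phi^\tau(\Gamma(w))$ is holomorphic in $w\in\PP^1$, and hence constant.
The eigenvalues at $q$ therefore agree with those at $p$ modulo $\ZZ\mu_1$.
They occur in opposite pairs.
Thus they are $\pm(\mu_k+m_k\mu_1)$ for $k\ge2$, and $\pm m_1\mu_1$ with an integer $m_1\ge0$.

In local coordinates centered at $q$, write $\Gamma(w)=\sum_{k\ge l}G_kw^{-k}$ with $G_l\neq0$.
By \eqref{BB}, the vector $G_l$ is an eigenvector for $-l\mu_1$.
Hence $l=m_1$, and $-k\mu_1$ is not an eigenvalue for $k>l$.
Comparing coefficients inductively, we find $G_k=0$ unless $l$ divides $k$.
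Injectivity of $\Gamma$ on $\CC$ forces $l=1$.
\end{proof}

We call these spheres \emph{edges}.
Relation \eqref{muprime} is the congruence familiar from graphs of torus actions \cite{GKM}, although no torus action is given here.

A \emph{corner} $c=(p;\mu_1,\dots,\mu_n)$ is a vertex together with one eigenvalue from each opposite pair, in any order.
It is a \emph{source} if all $\mu_k>0$.
The corner $c'=(q;\mu_1',\dots,\mu_n')$ of lemma \ref{lemedge} is \emph{adjacent to $c$ along $\mu_1$}.
Each corner defines a cone
\[
\sigma_c:=\{u\in\Hom(\Lambda,\RR):\ u(\mu_k)\ge0\text{ for all }k\}.
\]
By \eqref{muprime}, the cones $\sigma_c$ and $\sigma_{c'}$ share their facet in $\{u(\mu_1)=0\}$, and lie on opposite sides of it.

Given $c$, let $\ell\in\Hom(\Lambda,\ZZ)$ take the value $1$ on each $\mu_k$.
Consider the line of functionals
\begin{equation}\label{line}
u_s(\lambda):=\lambda+s\,\ell(\lambda),\qquad s\in\RR.
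\end{equation}

\begin{lem}\label{lemwalk}
There are corners $c=c_0,c_1,\dots,c_r$ and values $+\infty=s_0>s_1>\dots>s_{r+1}=-\infty$ such that $u_s$ is interior to $\sigma_{c_j}$ for $s_{j+1}<s<s_j$.
For $j\ge1$, the corner $c_j$ is adjacent to $c_{j-1}$ along some $\nu_j\in\cE$ with
\[
\ker u_{s_j}=\ZZ\nu_j,\qquad \ell(\nu_j)>0.
\]
The $\nu_j$ are distinct, and one of the $c_j$ is a source.
\end{lem}

\begin{proof}
Suppose $u_s(\nu)=0$ for some $\nu\in\cE$.
Then $\ell(\nu)\neq0$ and $u_s(\lambda)=\lambda-\nu\,\ell(\lambda)/\ell(\nu)$.
Since $\nu$ is primitive, $\ker u_s=\ZZ\nu$.
So the line leaves any cone through the relative interior of a facet, and enters the cone of the adjacent corner.

Start at large $s$, where $u_s$ is interior to $\sigma_c$, and decrease $s$.
At each crossing, $u_s(\nu_j)$ decreases through zero, so $\ell(\nu_j)>0$.
This happens at most once for each element of $\cE$.
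The functional $u_0$ is the inclusion $\Lambda\subset\RR$.
Hence $s=0$ is not a crossing, and its corner is a source.
\end{proof}

\section{Formal actions}\label{Act}

At each vertex $p$ we fix formal symplectic Birkhoff coordinates \cite{Bir}.
The completed local ring is then $\hO_p=\CC[[\xi,\eta]]$, with $\{\xi_k,\eta_l\}=\delta_{kl}$ and
\[
H=h(I)=H(p)+\mu_1I_1+\dots+\mu_nI_n+\dots,\qquad I_k:=\xi_k\eta_k.
\]
The substitution $(\xi_k,\eta_k)\mapsto(\eta_k,-\xi_k)$ reverses the signs of $\mu_k$ and $I_k$.
In this way we adapt the coordinates to any corner at $p$.

The monomial $\xi^\alpha\eta^\beta$ has \emph{weight} $\sum_k(\alpha_k-\beta_k)\mu_k\in\Lambda$.
For $u\in\Hom(\Lambda,\ZZ)$, put $J[u]:=\sum_ku(\mu_k)I_k$.
This does not depend on the corner at $p$.
A series $g$ of pure weight $\lambda$ satisfies
\begin{equation}\label{weight}
\{g,J[u]\}=u(\lambda)\,g,\qquad vg=\Omega_\lambda(I)\,g,\qquad \Omega_\lambda(0)=\lambda.
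\end{equation}
Here $\Omega_\lambda=\sum_k\lambda_k\partial_kh$, for $\lambda=\sum_k\lambda_k\mu_k$.

Fix one basis of $\Hom(\Lambda,\ZZ)$, for all vertices.
The corresponding $J[u]$ form the vector $J=(J_1,\dots,J_n)$ of \emph{actions} at $p$.
It is an invertible linear function of $I$.
Let $R:=\CC[[J]]$.
Let $e_{p,\lambda}$ be the monomial of weight $\lambda$ which is not divisible by any $I_k$.
Every $g\in\hO_p$ has a unique expansion
\begin{equation}\label{fourier}
g=\sum_{\lambda\in\Lambda}g_{p,\lambda}(J)\,e_{p,\lambda},\qquad g_{p,\lambda}\in R.
\end{equation}
We call the $g_{p,\lambda}$ \emph{Fourier coefficients}.
They refer to the formal quasi-periodic motion in imaginary time.
A change of corner affects them by signs only.

We now continue these objects along an edge $\Gamma$ from $c=(p;\mu)$ to $c'=(q;\mu')$.
Let $\fj$ be the kernel of the restriction map $\Gamma^{-1}\cO_{\tX}\to\cO_{\PP^1}$ of sheaves on $\PP^1$.
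For open $U\subseteq\PP^1$, put
\[
\cA(U):=\varprojlim_l\ \big(\Gamma^{-1}\cO_{\tX}/\fj^l\big)(U).
\]
Locally, take coordinates $(w,z)$ in which $\Gamma(w)=(w,0)$.
Then elements of $\cA$ are formal power series in $z$ with holomorphic coefficients in $w$.
The identity theorem holds for them, and $v$ and the Poisson bracket act on them.
Taylor expansion at $w=0$ embeds $\cA(\CC)$ into $\hO_p$.

The formal $\xi_1$-axis solves \eqref{BB}.
After rescaling $w$, uniqueness therefore gives $\xi_1\circ\Gamma=w$, and the remaining coordinates
\[
y:=(\eta_1,\xi_2,\eta_2,\dots,\xi_n,\eta_n)
\]
generate $\fj\hO_p$.
In particular all $I_k$ belong to this ideal.
By \eqref{weight}, a series $g$ of pure weight $\lambda$ satisfies
\begin{equation}\label{nil}
(v-\lambda)^lg\equiv0\pmod{\fj^l}\qquad\text{for all }l\ge1.
\end{equation}

\begin{lem}\label{lemext}
The Birkhoff coordinates $\xi,\eta$ belong to $\cA(\CC)$.
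With $w$ identified with $\xi_1$, they give $\cA(U)=\cO(U)[[y]]$ for every open $U\subseteq\CC$.
\end{lem}

\begin{proof}
Fix $l$ and compute modulo $\fj^l$.
Suppose $g\in\hO_p$, and $(v-\lambda)g$ is the Taylor series of a section over $\CC$.
We claim the same for $g$.

In local coordinates $(w,z)$ we have $v=(\mu_1w+O(z))\partial_w+O(z)\partial_z$.
Let $\phi_i(w)$ collect the coefficients of $g$ of degree $i<l$ in $z$.
They satisfy a triangular linear system
\[
\mu_1w\,\phi_i'=B_i(w)\phi_i+b_i(w).
\]
Here $B_i$ is holomorphic, and $b_i$ involves only $(v-\lambda)g$ and the $\phi_j,\phi_j'$ with $j<i$.
Formal power series solutions at a singularity of the first kind converge; see \cite{CL}, chapter 4, theorem 3.1.
To absorb the inhomogeneity, append a constant component.
By induction, all $\phi_i$ converge near $w=0$.

At every $w\neq0$ the analogous linear system is regular.
So $g$ continues along all paths in $\CC^*$.
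It is single-valued near $0$, and hence on $\CC$.
This proves the claim.

By \eqref{nil}, applying the claim $l$ times shows that every series of pure weight belongs to $\cA(\CC)$.
The canonical commutation relations of $\xi,\eta$ persist by the identity theorem.
Their differentials are therefore independent at every $w\in\CC$.
Since $\xi_1\equiv w$ and $y\equiv0$ modulo $\fj$, they are formal coordinates along $\Gamma(\CC)$.
\end{proof}

In the same way, the Birkhoff coordinates $\xi',\eta'$ of $c'$ and their actions $J'$ are defined over $\PP^1\setminus\{0\}$.

\begin{lem}\label{lemglue}
Over $\CC^*$ we have $J'=J$.
Moreover there are units $\rho_k\in R$ such that
\begin{equation}\label{glue}
\xi_1'=\rho_1(J)\,w^{-1},\quad
\xi_k'=\rho_k(J)\,w^{m_k}\xi_k,\quad
\eta_k'=\rho_k(J)^{-1}w^{-m_k}\eta_k\quad(k\ge2).
\end{equation}
\end{lem}

\begin{proof}
Laurent expansion in $w$ decomposes any $g\in\cO(\CC^*)[[y]]$ into parts of pure weight $\nu\in\Lambda$.
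On such a part, $v-\lambda$ is multiplication by $\Omega_\nu(I)-\lambda$.
This is a unit unless $\nu=\lambda$.
Hence \eqref{nil} implies that $g$ has pure weight $\lambda$.
Condition \eqref{nil} does not refer to coordinates.
Thus $\xi_k'$ and $\eta_k'$ have pure weights $\mu_k'$ and $-\mu_k'$ in the coordinates $(w,y)$ as well.

Since $\eta_1=I_1/w$, each space of pure weight is generated over $R$ by a single monomial.
By \eqref{muprime}, this gives formulas of the shape \eqref{glue}, with coefficients $\rho_k\in R$ for $\xi_k'$ and $\tilde\rho_k\in R$ for $\eta_k'$.

The first identity of \eqref{weight} holds in both coordinate systems.
Therefore $J[u]-J'[u]$ Poisson commutes with all $\xi_k',\eta_k'$.
It is constant, and it vanishes on the edge.
So $J'=J$.
By \eqref{muprime}, this includes $I_k'=I_k$ for $k\ge2$, whence $\rho_k\tilde\rho_k=1$.
Finally $\rho_1(0)\ne0$, because $\xi_1'$ does not vanish identically on the edge.
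\end{proof}

\section{A zero estimate for Fourier coefficients}\label{Zer}

Bounds on vanishing orders are a classical route to algebraicity of formal varieties; see Hartshorne \cite{Har} and Bost \cite{Bos}.
We need such a bound relative to the ring $R$ of actions.
It comes from counting poles on the edges.

For each edge, $\Sigma:=\Gamma^{-1}(\tX\setminus X)$ is a finite subset of $\CC^*$.
For $w\in\Sigma$, lemma \ref{lemcomp} provides a holomorphic germ $\theta$ at $\Gamma(w)$, without zeros in $X$, such that all $\theta x_j$ are holomorphic.
Sum the vanishing orders of the germs $\theta\circ\Gamma$ over $\Sigma$.
Let $\kappa$ be the largest of these sums, over all edges.

Consider a finite expression
\begin{equation}\label{fsum}
f=\sum_i r_i(J)\,f_i(x),\qquad r_i\in R,
\end{equation}
where the $f_i$ are polynomials on $\CC^N$ of degree at most $d$.
It defines an element of $\hO_p$ at every vertex, with Fourier coefficients $f_{p,\lambda}$.
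By lemma \ref{lemglue}, it also defines an element of $\cA(\PP^1\setminus\Sigma)$ on every edge.
The Taylor series of this element at $0$ and $\infty$ are those at the two vertices.

\begin{lem}\label{lemzero}
There is a constant $C$, independent of $d$ and $f$, with the following property.
Suppose $f_{p,\lambda}=0$ for all vertices $p$ and all $\lambda$ with $\deg e_{p,\lambda}\le Cd$.\\
Then $f=0$ in $\hO_p$, for every vertex $p$.
\end{lem}

\begin{proof}
Assume that some Fourier coefficient is nonzero.
We will find a nonzero one of degree $\deg e_{p,\lambda}\le Cd$.

\emph{Step 1: leading terms.}
Let $K$ be the least order in $J$ of any $f_{p,\lambda}$, over all $p$ and $\lambda$.
Fix a monomial $J^\gamma$ of degree $K$ which occurs in one of them.
Let $a_{p,\lambda}$ be the coefficient of $J^\gamma$ in $f_{p,\lambda}$.
For each corner $c=(p;\mu)$, put
\[
S_c:=\{\lambda\in\NN_0\mu_1+\dots+\NN_0\mu_n:\ a_{p,\lambda}\neq0\}.
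\]
At least one $S_c$ is nonempty.

\emph{Step 2: the two ends of an edge.}
Let $c'$ be adjacent to $c$ along $\mu_1$.
For $\alpha=(\alpha_2,\dots,\alpha_n)\in\ZZ^{n-1}$, abbreviate $\alpha\cdot\mu:=\sum_{k\ge2}\alpha_k\mu_k$ and $e_\alpha:=e_{p,\alpha\cdot\mu}$.
Substitute $\eta_1=I_1/w$ and $\xi_k\eta_k=I_k$.
Over $\CC^*\setminus\Sigma$ we obtain a unique expansion
\begin{equation}\label{fedge}
f=\sum_{\alpha\in\ZZ^{n-1}}\ \sum_{\beta\in\NN_0^n}f_{\alpha\beta}(w)\,J^\beta e_\alpha.
\end{equation}
Compare this with \eqref{fourier} at $w=0$.
For $j\ge0$, the monomial of weight $\alpha\cdot\mu+j\mu_1$ is $w^je_\alpha$.
For $j<0$ it is $I_1^{|j|}w^je_\alpha$, which raises the order in $J$.
Hence $f_{\alpha\beta}=0$ for $|\beta|<K$, and $g_\alpha:=f_{\alpha\gamma}$ satisfies
\begin{equation}\label{atzero}
g_\alpha(w)=\sum_{j\ge0}a_{p,\,\alpha\cdot\mu+j\mu_1}\,w^j\qquad\text{near }w=0.
\end{equation}

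The same reasoning applies in the coordinates of $c'$.
We convert the result by \eqref{glue}.
At the lowest order $K$, only the constants $\rho_k(0)\ne0$ enter.
With $\alpha\cdot m:=\sum_{k\ge2}\alpha_km_k$, we find
\begin{equation}\label{atinf}
g_\alpha(w)=\sum_{j\le\alpha\cdot m}\epsilon_{\alpha j}\ a_{q,\,\alpha\cdot\mu+j\mu_1}\,w^j\qquad\text{near }w=\infty,
\end{equation}
for certain constants $\epsilon_{\alpha j}\neq0$.
Here we have used $\alpha\cdot\mu+j\mu_1=\alpha\cdot\mu'+(\alpha\cdot m-j)\mu_1'$.

From now on let $\alpha\in\NN_0^{n-1}$.
By \eqref{atzero}, the set $S_c$ consists of those $\alpha\cdot\mu+j\mu_1$ for which $w^j$ occurs in $g_\alpha$ at $0$.
By \eqref{atinf}, the set $S_{c'}$ is described in the same way at $\infty$.
In particular, $S_c\ne\emptyset$ implies $S_{c'}\neq\emptyset$.

\emph{Step 3: counting poles.}
Suppose $\alpha\in\NN_0^{n-1}$ is componentwise minimal with $g_\alpha\not\equiv0$.
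Near a point of $\Sigma$, the product $\theta^df$ has holomorphic coefficients.
Consider its coefficient of $J^\gamma e_\alpha$ in the expansion \eqref{fedge}.
Since $f$ has order at least $K$ in $J$, no term of $\theta^d$ which contains an action contributes.
Neither does a product $e_{\alpha'}e_{\alpha''}$ which produces an action.
Only factorizations of $e_\alpha$ with $\alpha',\alpha''\in\NN_0^{n-1}$ remain.
By minimality of $\alpha$, the coefficient equals $(\theta\circ\Gamma)^dg_\alpha$.

So $g_\alpha$ is a rational function with at most $\kappa d$ poles in $\CC^*$, counted with multiplicity.
Let $j_0$ be its lowest exponent at $0$, and $j_\infty$ its highest exponent at $\infty$.
The difference $j_\infty-j_0$ counts zeros minus poles in $\CC^*$.
Therefore
\begin{equation}\label{jump}
j_\infty-j_0\ge-\kappa d.
\end{equation}

\emph{Step 4: a walk through the cones.}
Choose $c$ with $S_c\neq\emptyset$, and apply lemma \ref{lemwalk}.
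All $S_{c_j}$ are nonempty, by step 2.
Define
\[
\varphi(s):=\min\{u_s(\lambda):\ \lambda\in S_{c_j}\}\ \ge0,\qquad s_{j+1}<s<s_j.
\]
Only the componentwise minimal elements of $S_{c_j}$ matter.
By Dickson's lemma they are finite in number.
Hence $\varphi$ is concave and piecewise affine on each interval.
Its slope is $\ell(\lambda)$, for the minimizing $\lambda$.
As $s$ decreases within an interval, the slope does not decrease.

Now consider a crossing $s_j$.
Use the notation of steps 2 and 3 for the corners $c_{j-1},c_j$, with $\mu_1=\nu_j$.
The numbers $u_{s_j}(\mu_k)$, $k\ge2$, are positive, and $\ker u_{s_j}=\ZZ\mu_1$.
Hence a unique $\alpha\in\NN_0^{n-1}$ minimizes $u_{s_j}(\alpha\cdot\mu)$ subject to $g_\alpha\not\equiv0$.
This $\alpha$ is componentwise minimal.
Just above $s_j$, the minimizer for $\varphi$ is $\alpha\cdot\mu+j_0\nu_j$.
Just below $s_j$, it is $\alpha\cdot\mu+j_\infty\nu_j$.
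By \eqref{jump}, the slope drops by at most $\kappa d\,\ell(\nu_j)$ as $s$ decreases through $s_j$.

Near $s=+\infty$ the slope is $\min\ell(S_c)$.
Near $s=-\infty$ it is nonpositive, because $\varphi\ge0$.
Consequently
\[
\min_{\lambda\in S_c}\ell(\lambda)\ \le\ \kappa d\sum_{\nu\in\cE}|\ell(\nu)|.
\]
For $\lambda\in S_c$ we have $\ell(\lambda)=\deg e_{p,\lambda}$ and $f_{p,\lambda}\neq0$.
The functional $\ell$ depends only on $c$, and there are finitely many corners.
This provides $C$.
\end{proof}

\section{The compact singular fiber}\label{Fib}

This section is needed for theorem \ref{thmab} only.
Its convergence assumption will be verified in section \ref{Pro}.
The picture is that of a totally degenerate abelian variety, glued from toric pieces as in Mumford's construction \cite{Mum72}.

\begin{lem}\label{lemfib}
Suppose the Birkhoff coordinates converge at every vertex.\\
Then there are an open set $W\subset\tX$ containing all vertices, a ball $B\subset\CC^n$ around $0$, and a proper holomorphic map $J:W\to B$ which agrees with the actions near each vertex.
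Its components Poisson commute with each other and with $H$.
Their differentials are independent on a dense subset of $W$.
\end{lem}

\begin{proof}
Choose $\delta>0$ such that the polydiscs $U_p=\{|\xi_k|,|\eta_k|<\delta\}$ are disjoint and relatively compact in their charts.
Write $J_p$ for the actions on $U_p$.

The flow $\Phi_h^t$ of the normal form $h(I)$ is defined for all $t$, at all $(\xi,\eta)\in\CC^{2n}$ with small $I$.
The formula $\Phi_h^{-t}\circ(\xi,\eta)\circ\Phi^t$ therefore continues the Birkhoff chart analytically along $\Gamma(\CC)$, for each edge.
By the identity theorem, the expansions of these holomorphic germs are those of lemma \ref{lemext}.
So lemma \ref{lemglue} applies to them.
The inverse germs define a holomorphic map $\Psi$ from a neighborhood of the $\xi_1$-axis in $\CC^{2n}$ to $\tX$.

\emph{Step 1: sheets.}
Let $\TT:=\Hom(\Lambda,\CC^*)$, and let $e^t\in\TT$ denote $\lambda\mapsto e^{t\lambda}$.
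For a corner $c=(p;\mu)$, put $D_c:=\{z\in\TT:|z(\mu_k)|<\delta\text{ for all }k\}$.
Define $\psi_c:D_c\to U_p$ by $\xi_k=z(\mu_k)$ and $\eta=0$.

A \emph{sheet} consists of a holomorphic map $\psi:\TT\to\tX$ and a section $z\mapsto J^z$ of $\psi^{-1}\cO_{\tX}^n$, such that
\[
\psi(e^tz)=\Phi^t\psi(z),\qquad J^{e^tz}\circ\Phi^t=J^z.
\]
The sheet \emph{contains} $c$ if, for some $a\in\TT$, we have $\psi(z)=\psi_c(az)$ and $J^z=J_p$ whenever $az\in D_c$.

Every source is contained in a sheet.
Indeed, take $\psi(z):=\Phi^t\psi_c(e^{-t}z)$ and $J^z:=J_p\circ\Phi^{-t}$, for large real $t$.

A sheet which contains $c$ also contains each adjacent corner $c'=(q;\mu')$.
To see this, translate so that $a=1$.
Consider the connected set
\[
E:=\{z\in\TT:\ |z(\mu_1)|<r,\ |z(\mu_k)|<\varepsilon\text{ for }k\ge2\},
\]
with $r$ large and then $\varepsilon$ small.
On $E$, the identity theorem gives $\psi(z)=\Psi(z(\mu_1),\dots,z(\mu_n),0)$, and $J^z$ is the continuation of $J_p$ along the edge.
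Define $a'\in\TT$ by $a'(\mu_k'):=\rho_k(0)$.
On $\{\eta=0\}$, lemma \ref{lemglue} gives $\eta'=0$ and $\xi_k'=(a'z)(\mu_k')$.
Thus $\psi(z)=\psi_{c'}(a'z)$ and $J^z=J_q$ on a nonempty open subset of $\{a'z\in D_{c'}\}$.
By connectedness, they hold on all of that set.

Adjacency is symmetric.
By lemma \ref{lemwalk}, every corner is therefore contained in a sheet.
Fix finitely many sheets which together contain all corners.

\emph{Step 2: compactness.}
The cones of the corners in any one sheet cover $\Hom(\Lambda,\RR)$.
Indeed, their union is closed, and a generic segment can leave one of them only for an adjacent one.
We claim the following.

\begin{itemize}
\item[($*$)] Given neighborhoods $N_p$ of the vertices, there is a $T$ with this property. For each of our sheets and each $z\in\TT$, there are $t\in[0,T]$ and a corner $c=(p;\mu)$ of the sheet such that $ae^tz\in D_c$ and $\Phi^t\psi(z)\in N_p$.
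\end{itemize}

Put $u:=-\log|e^tz|\in\Hom(\Lambda,\RR)$.
It lies in the cone of some corner of the sheet.
So it suffices to achieve $|u(\nu)|>b$ for all $\nu\in\cE$, with a large constant $b$ independent of $z$.
Now $u(\nu)=-\log|z(\nu)|-t\nu$.
Each $\nu$ excludes only a $t$-interval of length $2b/|\nu|$.
Any $T>\sum_\nu2b/|\nu|$ proves ($*$).

Let $Z$ be the closure of the union of the images of our sheets.
It is invariant under the flow, and it contains all sets $U_p\cap\{J_p=0\}$.
Let $T$ be given by ($*$) for $N_p=U_p$.
Then $Z\subset\Phi^{[-T,0]}(\bigcup_p\overline U_p)$.
Hence $Z$ is compact.

\emph{Step 3: the actions near $Z$.}
Choose open neighborhoods $V_p$ of the vertices with $\Phi^{[0,T]}V_p\subset U_p$.
Suppose $\psi(z)\in V_p$.
The corner in ($*$) must then belong to $p$, because the polydiscs are disjoint.
Flow invariance gives
\begin{equation}\label{germ}
J^z=J_p\qquad\text{whenever }\psi(z)\in V_p.
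\end{equation}
It also gives $J_p(\psi(z))=0$.
Thus $Z\cap V_p=\{J_p=0\}\cap V_p$.

Apply ($*$) once more, with compact neighborhoods $N_p\subset V_p$, and pass to the closure.
For each $x\in Z$ we obtain a real $t$ with $\Phi^tx\in V_p$, for some $p$.
Define the germ of $J$ at $x$ as $J_p\circ\Phi^t$.
Any two such choices are defined on a common connected neighborhood of $x$.
It contains a point $\psi(z)$ at which both equal $J^z$, by \eqref{germ}.
So the germ is well defined.

This section over the compact set $Z$ extends to a holomorphic map $J$ on a neighborhood of $Z$.
Locally, $J$ is a flow translate of some $J_p$.
After shrinking the neighborhood, $J$ therefore has zero set $Z$, and the asserted commutation and independence properties.
Choose a relatively compact open neighborhood $W'$ of $Z$ inside it.
Choose a ball $B$ around $0$ disjoint from $J(\partial W')$.
Then $J$ is proper on $W:=W'\cap J^{-1}(B)$.
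\end{proof}

\section{Proof of main results}\label{Pro}

\emph{Proof of theorem \ref{thmint}.}
Let $\mathcal K$ be the field of meromorphic functions on $X$, or of rational functions in the algebraic case.
Let $\mathcal F:=\{g\in\mathcal K:vg=0\}$ be the subfield of first integrals.
We detect its elements by Wronskians, as in \cite{Per}.

The hypothesis of lemma \ref{lemzero} involves at most $C'd^n$ Fourier coefficients, for $d\ge1$.
Take any $k>C'd^n$ polynomials $f_1,\dots,f_k$ of degree at most $d$.
These Fourier coefficients of \eqref{fsum} depend $R$-linearly on $(r_1,\dots,r_k)\in R^k$.
Since $R$ is a domain, they all vanish for some nonzero vector.
By the lemma,
\[
r_1(J)f_1+\dots+r_k(J)f_k=0\qquad\text{in }\hO_{p_0}.
\]
The derivation $v$ annihilates the $r_i(J)$.
Applying it repeatedly, we see that the Wronskian $\det(v^{j-1}f_i)_{i,j\le k}$ vanishes in the domain $\hO_{p_0}$.
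The Wronskian is holomorphic on $X$, so it vanishes identically.
By the Wronskian criterion in the differential field $(\mathcal K,v)$, the $f_i$ are linearly dependent over $\mathcal F$.

The number of monomials of degree at most $d$ in $n+1$ variables grows like $d^{n+1}$.
Hence any $n+1$ of the coordinates $x_j$ are algebraically dependent over $\mathcal F$.
Differentiate the minimal polynomials of the $x_j$ over a transcendence basis chosen among them.
This shows that the $dx_j$ span at most $n$ dimensions over $\mathcal K$, modulo the span of $d\mathcal F$.
They span $2n$ dimensions in total.
So $\mathcal F$ contains $n$ functionally independent elements.
The field $\mathcal F$ is stable under $g(x)\mapsto\overline{g(\bar x)}$.
We may therefore choose them real, and we may include $H$.

It remains to prove involution.
Write a first integral as $f/g$, with $f,g\in\hO_{p_0}$.
Then $g\,Q(v)f=f\,Q(v)g$ for every polynomial $Q$.
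On each finite jet space at $p_0$, the weight spaces are the generalized eigenspaces of $v$.
The projection onto weight $\lambda$ is therefore a polynomial in $v$.
Letting the order of the jets tend to infinity, we obtain $g\,f_{p_0,\lambda}=f\,g_{p_0,\lambda}$ for all $\lambda$.
Choose $\lambda$ with $g_{p_0,\lambda}\neq0$.
Then
\begin{equation}\label{frac}
f/g=f_{p_0,\lambda}(J)/g_{p_0,\lambda}(J).
\end{equation}
Functions of $J$ Poisson commute.
This proves the theorem.
\hfill$\square$

\bigskip
For theorem \ref{thmab} we quote two convergence results.

\emph{Malgrange's singular Frobenius theorem} \cite{Mal}.
Let $\omega_1,\dots,\omega_n$ be germs of holomorphic $1$-forms such that the zero set of $\omega_1\wedge\dots\wedge\omega_n$ has codimension at least two.
Suppose $\omega_k=\sum_la_{kl}\,dG_l$ with formal power series $G_1,\dots,G_n$ and an invertible formal matrix $(a_{kl})$.
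Then such a representation also exists with convergent series.

\emph{Ito's theorem} \cite{Ito}.
Suppose a holomorphic Hamiltonian with $n$ degrees of freedom has $n$ functionally independent holomorphic first integrals near a nonresonant equilibrium.
Then it possesses convergent symplectic Birkhoff coordinates there.

\medskip
\emph{Proof of theorem \ref{thmab}.}
We first verify the assumption of lemma \ref{lemfib}.
At a vertex $p$, let $\mathcal N$ be the module of germs of holomorphic $1$-forms $\omega$ with $\omega\wedge dF_1\wedge\dots\wedge dF_n=0$.
After clearing denominators, $\mathcal N$ is the kernel of a map between finite free modules.
Completion is exact.
Hence $\widehat{\mathcal N}$ consists of the formal $1$-forms which satisfy the same equation.

The argument for \eqref{frac} applies at $p$.
Over the fraction field of $\hO_p$, the $dF_k$ therefore span the same space as the $dI_k=\eta_k\,d\xi_k+\xi_k\,d\eta_k$.
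If $\sum_ka_k\,dI_k$ has coefficients in $\hO_p$, then $a_k\xi_k$ and $a_k\eta_k$ belong to $\hO_p$.
By unique factorization, so does $a_k$.
Thus $\widehat{\mathcal N}$ is free with basis $dI_1,\dots,dI_n$.

By Nakayama's lemma, $\mathcal N$ has generators $\omega_k=\sum_la_{kl}\,dI_l$, $1\le k\le n$, with an invertible formal matrix.
The coefficients of $\omega_1\wedge\dots\wedge\omega_n$ generate the ideal $\prod_k(\xi_k,\eta_k)$ of $\hO_p$.
This ideal has height two, so their zero set has codimension two.
Malgrange's theorem provides independent holomorphic germs $G_k$ with $dG_k\in\mathcal N$.
They are first integrals, because all forms in $\mathcal N$ annihilate $v$.
By Ito's theorem, we may choose convergent Birkhoff coordinates at every vertex.

Now let $J:W\to B$ be given by lemma \ref{lemfib}.
Its critical values form a closed null set, by properness and Sard's theorem.
The regular fibers therefore fill an open dense subset of $W$.
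Let $A$ be a component of a regular fiber, through a point $x^0\in X$ near $p_0$ at which the $F_k$ are holomorphic.
Then $A$ is compact and Lagrangian.
The Hamiltonian vector fields of the $J_k$ commute and frame its tangent bundle.
Hence $A$ is a complex torus.
The holomorphic field $v$ is tangent to $A$, and therefore constant on it.

By lemma \ref{lemcomp}, the set $A\setminus X$ is a divisor, and the $x_j$ restrict to meromorphic functions on $A$.
They embed $Y:=A\cap X$ into $\CC^N$.
So $A$ has $n$ algebraically independent meromorphic functions, and is an abelian variety.
The embedding is then algebraic.
It is closed, because $A$ is compact and $X$ is closed in $\CC^N$.
Thus $Y$ is an abelian leaf.
By \eqref{frac}, the $F_k$ commute with the $J_l$ near $p_0$.
They are constant along $Y$, by the identity theorem.
This proves the first assertion.

In the algebraic case, all data, including the $F_k$, are defined over a finitely generated field $\Bbbk\subset\CC$.
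Choose $x^0$ as above, outside the countably many proper subvarieties of $X$ defined over $\Bbbk$.
Consider the abelian variety $A$, its divisor and constant vector field, the embedding of $Y$, and the point of $Y$ which maps to $x^0$.
They are defined over a finitely generated $\Bbbk$-algebra $\mathcal B\subset\CC$.
After inverting one element of $\mathcal B$, they form a family of pointed abelian leaves over $\mathrm{Spec}\,\mathcal B$, along which the $F_k$ are constant.
The marked points define a morphism $\mathrm{Spec}\,\mathcal B\to X$ over $\Bbbk$.
It is dominant, by the choice of $x^0$.
By Chevalley's theorem, its image contains a nonempty Zariski open set.
\hfill$\square$

\bigskip
\emph{Proof of corollary \ref{coriff}.}
The two theorems show that (ii) implies (iii).
Solutions on abelian leaves are meromorphic, so (iii) implies (i).

For the remaining implication we use the extension theorem of Levi and Rothstein \cite{Rot,Siu}.
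Let $D$ be a ball, and let $g$ be holomorphic on $D\times\{|t|<r\}$.
Suppose $g(x,\cdot)$ extends meromorphically to $\CC$ for all $x$ in a nonempty open subset of $D$.
Then $g$ extends meromorphically to $D\times\CC$.
In particular, every $g(x,\cdot)$ extends.
Apply this to the components of the local flow, on small coordinate balls $D\subset X$.
The interior of the set of initial values with meromorphic solutions is therefore closed.
Since $X$ is connected, (i) implies (ii).
\hfill$\square$

\section{Examples and counterexamples}\label{Exa}

\subsection{The Kovalevskaya top and the Neumann system}
At zero area constant, the Kovalevskaya top lives on the symplectic leaf
\[
X=\{(m,\gamma)\in\CC^6:\ \gamma\cdot\gamma=1,\ m\cdot\gamma=0\},\qquad
H=\tfrac12(m_1^2+m_2^2+2m_3^2)+\gamma_1.
\]
The real energy levels are compact.
The upright position $m=0$, $\gamma=(1,0,0)$ has eigenvalues $\pm1,\pm\sqrt2$.
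By corollary \ref{coriff}, meromorphy alone already forces an additional integral and a solution in theta functions.

In arbitrary dimension, consider the Neumann potential $\frac12\sum_{k=0}^na_kq_k^2$ on the sphere $S^n$, with $a_0>\dots>a_n$.
Its general solution is meromorphic \cite{Mum84}.
At the maximum we have $\mu_k^0=\sqrt{a_0-a_k}$.
All our assumptions therefore hold for almost all coefficients, and for every $n$.

\subsection{Without compactness}
On $\CC^4$, with canonical pairs $(\xi,\eta)$ and $(x,y)$, let
\[
H=\xi\eta+\tfrac12y^2-\tfrac12(2+\xi)x^2.
\]
The equations are $\dot\xi=\xi$, $\ddot x=(2+\xi)x$, $\dot\eta=-\eta+\frac12x^2$.
They are successively linear, so all solutions are entire.
The origin satisfies (S), with eigenvalues $\pm1,\pm\sqrt2$.

Along the $\xi$-axis, the normal variational equation is the modified Bessel equation of order $\sqrt8$, in the variable $2\sqrt\xi$.
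Its differential Galois group is $SL_2(\CC)$.
By the Morales--Ramis theorem there is no second rational integral; see \cite{Mor} for both facts.
So (P) and (S) alone do not imply rational integrability.

\subsection{A center in place of the saddle}
With $I:=\frac12(\xi^2+\eta^2)$, let
\[
H=\tfrac12(x+I)^2+\tfrac12y^2+\tfrac12I^2+\sqrt2\,I.
\]
All real levels are compact.
The origin is a nonresonant center, with frequencies $1$ and $\sqrt2$.
Here $I$ is constant and $x+I$ oscillates harmonically.
Therefore $\xi+\mi\eta$ is a constant multiple of $\exp(at+b\cos t+c\sin t)$.
All solutions are entire, and generically of infinite order.
Solutions on abelian leaves have order at most two.
So the conclusion of theorem \ref{thmab} fails.

\subsection{Resonance}
The spherical pendulum satisfies (P) and (C).
Its upright position is a real saddle with resonant eigenvalues $\pm1,\pm1$.
Almost every real orbit is Zariski dense in a two-dimensional level set of energy and angular momentum.
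Complex rotations around the vertical axis cover these level sets by rational curves.
Abelian varieties contain no rational curves.
Again the conclusion of theorem \ref{thmab} fails.

The last two systems are still Liouville integrable.
Whether (P) and compact real energy levels always imply the conclusion of theorem \ref{thmint}, without any assumption on equilibria, remains open.

\end{document}
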